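\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\rmR}{\mathrm{R}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\rmQ}{\mathrm{Q}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\td}{\mathsf{td}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\wt}{\widehat{\mathsf{t}}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sHom}{\mathcal{H}om}
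\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Virasoro constraints via integration by parts]{Virasoro constraints for stable pairs\\ via integration by parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Moreira, Oblomkov, Okounkov, and Pandharipande that stable pairs on toric 3-folds satisfy the stationary Virasoro constraints. Each constraint is the leading term of one integration by parts on the derived loop space of the moduli of stable pairs. Neither Gromov-Witten theory nor the torus action is used. The proof yields the constraints for all descendents, stationary or not, on every nonsingular projective 3-fold with only $(p,p)$-cohomology.
\end{abstract}

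\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Stable pairs}
Fix a nonsingular complex projective 3-fold $X$. The projective scheme $P_n(X,\beta)$ parametrizes morphisms $\OO_X\to F$ with 0-dimensional cokernel, where $F$ is a pure 1-dimensional sheaf of class $\beta\in H_2(X,\mathbb{Z})$ with $\chi(F)=n$. It carries a virtual class \cite{PT} of dimension
\[d_\beta=\int_\beta c_1\,,\qquad c_i=c_i(T_X)\,.\]
Let $\II=[\OO\to\mathbb{F}]$ be the universal pair on $P_n(X,\beta)\times X$, viewed as a complex in degrees 0 and 1, and let $\pi$ be the projection to $P_n(X,\beta)$. The \emph{descendents} of $\gamma\in H^*(X)=H^*(X,\qq)$ are
\begin{equation}\label{desc}
\ch_i(\gamma)=\pi_*\big(\ch_i(\mathbb{F}-\OO)\cdot\gamma\big)=-\pi_*\big(\ch_i(\II)\cdot\gamma\big)\,.
\end{equation}
Let $\bbD^X_\PT$ be the free commutative $\qq$-algebra on symbols $\ch_i(\gamma)$, $i\geq 0$, which are linear in $\gamma$. Interpreting the symbols by \eqref{desc}, we set
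\[\big\langle D\big\rangle^{X,\PT}_\beta=\sum_{n\in\mathbb{Z}}q^n\int_{[P_n(X,\beta)]^{vir}}D\,,\qquad D\in\bbD^X_\PT\,.\]
The symbols with $\gamma\in H^{>0}(X)$ generate the \emph{stationary} subalgebra $\bbD^{X+}_\PT$.

\subsection{Virasoro constraints for stable pairs}
From now on, $X$ has only $(p,p)$-cohomology. We recall the operators of \cite{MOOP}. For $k\geq -1$, let $\rmR_k$ be the derivation of $\bbD^X_\PT$ with
\[\rmR_k\big(\ch_i(\gamma)\big)=\prod_{j=0}^k(i+d-3+j)\cdot\ch_{i+k}(\gamma)\,,\qquad\gamma\in H^{2d}(X)\,,\]
where $\ch_{-1}=0$. Let
\[\rmT_k=-\frac12\sum_{a+b=k+2}(-1)^{d^Ld^R}(a+d^L-3)!\,(b+d^R-3)!\,\ch_a\ch_b(c_1)+\frac1{24}\sum_{a+b=k}a!\,b!\,\ch_a\ch_b(c_1c_2)\,.\]
Here $\ch_a\ch_b(\gamma)$ indicates a sum of terms $\ch_a(\gamma^L)\ch_b(\gamma^R)$ over a K\"unneth decomposition
\[\Delta_*\gamma=\sum\gamma^L\otimes\gamma^R\,,\qquad \gamma^L\in H^{2d^L}(X)\,,\quad\gamma^R\in H^{2d^R}(X)\,,\]
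and terms containing the factorial of a negative number are omitted. The Virasoro operators are
\[\calL^\PT_k(D)=\rmT_k\,D+\rmR_k(D)+(k+1)!\,\rmR_{-1}\big(\ch_{k+1}(\pt)\,D\big)\,,\]
where $\pt\in H^6(X)$ is the class of a point. The main theorem of Moreira, Oblomkov, Okounkov, and Pandharipande is the following.

\begin{theorem}[\cite{MOOP}]\label{toric}
If $X$ is a nonsingular projective toric 3-fold, then
\[\big\langle\calL^\PT_k(D)\big\rangle^{X,\PT}_\beta=0\]
for all $\beta\in H_2(X,\mathbb{Z})$, $k\geq-1$, and $D\in\bbD^{X+}_\PT$.
\end{theorem}

Toric varieties have only $(p,p)$-cohomology, so Theorem \ref{toric} is a special case of the result proven here, which is \cite[Conjecture 3]{MOOP}.

\begin{theorem}\label{main}
If $X$ is a nonsingular projective 3-fold with only $(p,p)$-cohomology, then
\[\big\langle\calL^\PT_k(D)\big\rangle^{X,\PT}_\beta=0\]
for all $\beta\in H_2(X,\mathbb{Z})$, $k\geq-1$, and $D\in\bbD^{X}_\PT$.
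\end{theorem}

The proof of Theorem \ref{toric} in \cite{MOOP} starts from the Virasoro constraints in Gromov-Witten theory \cite{Giv} and the descendent GW/PT correspondence \cite{OOP,PP}. A long calculation then shows that the correspondence matches the two sets of operators. To our knowledge, no other proof has appeared, and the authors of \cite{MOOP} ask for one within the theory of sheaves. The Gromov-Witten constraints have recently been announced for all targets \cite{LW}, but their transfer to stable pairs still requires the correspondence and the matching calculation.

Moreira \cite{Mor} extended the conjecture beyond $(p,p)$-cohomology and verified it in two further geometries. Analogous constraints for sheaves on curves and surfaces and for quivers have been proven by wall-crossing \cite{Bo,BLM,LM}. None of these results is used below.

\subsection{Path of the proof}
The Virasoro constraints of a matrix model come from integrating by parts against the vector fields $y\mapsto y^{k+1}$ on a matrix algebra \cite{MM}. We carry out the same calculation for stable pairs.

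Let $\bP$ be the derived moduli space of stable pairs. Over the loop space $L\bP$, the universal complex has a tautological automorphism $g$. The role of the matrix is played by $y=g-1$. The proof has three steps.
\begin{enumerate}
\item[(i)] Functions on $L\bP$ can be integrated, and every divergence has integral zero.
\item[(ii)] To leading order, the integral of a product of traces of powers of $y$ is a descendent invariant.
\item[(iii)] The trace-free part of $y^{k+1}$ is a vector field on $L\bP$. To leading order, it acts on traces by the derivation part of $\calL^\PT_k$, and its divergence is the rest of $\calL^\PT_k$.
\end{enumerate}

Besides the basic formalism of derived schemes, we quote three general results. They are stated where needed: the Hochschild description of the Chern character (A), virtual Riemann-Roch (B), and the construction of $\bP$ (C). None of them involves Virasoro operators.

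Step (i) adapts ideas of Markarian \cite{Mar}. Answering a question of Feigin, he interpreted the Todd class of a nonsingular variety as an invariant volume form. For nonsingular varieties, the integral of Section \ref{integral}, its invariance, and the argument for Proposition \ref{lef} are essentially his; see \cite{BN,KP} for the language of loop spaces. Proposition \ref{cardy} is a version in families of the Cardy condition \cite{CW}. Our contribution is to observe that the invariance holds for derived moduli spaces and that it implies the Virasoro constraints.

\subsection{Plan of the paper}
Section \ref{loops} establishes (i) and the general form of (ii), without reference to stable pairs. Section \ref{pairs} specializes to $\bP$, carries out (iii), and ends with an example.

\section{Integration on loop spaces}\label{loops}

\subsection{Overview}
Let $Z$ be a quasi-smooth derived scheme over $\cc$ of virtual dimension $d$ whose classical truncation is projective. We define an integral on the loop space of $Z$, prove a Stokes formula for it (Proposition \ref{stokes}), and compare it with the virtual class (Proposition \ref{leading}).

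\subsection{Conventions}
Derived schemes are quasi-compact and separated, and all functors are derived. A \emph{section} of a quasi-coherent complex $F$ is an element of $H^0(F)=\Hom(\OO,F)$. Pullbacks are often suppressed from the notation. We use base change, the projection and K\"unneth formulas, and the fact that external products of perfect complexes compactly generate the derived category of a product \cite[Section 3]{BFN}.

Perfect complexes are dualizable, so their endomorphisms have traces in the commutative ring $H^0(\OO)$. The trace is cyclic, additive on direct sums, multiplicative on tensor products, and invariant under transposition. The trace of the identity is the rank. All Koszul signs are contained in the symmetry of the tensor product.

\subsection{The loop space}\label{loopspace}
Let $\Delta:Z\to Z\times Z$ be the diagonal, let $\pr_1,\pr_2$ be the projections, and let $\OO_\Delta=\Delta_*\OO_Z$. The projection formula gives an identification
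\begin{equation}\label{restr}
H^0(Z\times Z,F\otimes\OO_\Delta)=H^0(Z,\Delta^*F)\,,
\end{equation}
natural in $F$ and compatible with products of sections. The \emph{loop space}
\[LZ=Z\times_{Z\times Z}Z\]
is the relative spectrum over $Z$ of the algebra $\OO_{LZ}=\Delta^*\OO_\Delta$. For a complex $W$ on $Z$, a section of $W$ over $LZ$ is therefore an element of $H^0(Z,W\otimes\OO_{LZ})$.

Suppose $W$ is perfect. Under \eqref{restr}, the identity of $W$ corresponds to a section
\[h_W\in H^0\big(Z\times Z,\ \sHom(\pr_2^*W,\pr_1^*W)\otimes\OO_\Delta\big)\,.\]
The \emph{monodromy} $g_W=\Delta^*h_W$ is an endomorphism of $W$ over $LZ$. By \eqref{restr}, the sections $h_W$ commute with all morphisms $W\to W'$ on $Z$ and satisfy $h_{W\otimes W'}=h_W\otimes h_{W'}$. Hence the same is true of the $g_W$.

If $S$ is a derived scheme and $N$ is perfect on $S\times Z$, the same definitions give $h_N$ on $S\times Z\times Z$ and $g_N$ on $S\times LZ$.

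\subsection{The integral}\label{integral}
Since $Z$ is quasi-smooth, $\OO_Z$ has finitely many nonzero cohomology sheaves, all coherent. So the total cohomology of a perfect complex on $Z$ is finite dimensional. For any $S$, pushforward along $\pi:S\times Z\to S$ therefore preserves perfect complexes, as can be checked on external products.

The functor $\Gamma(Z,-)$ preserves direct sums and so has a right adjoint. Let $\omega$ be the value of the adjoint on $\cc$, and let $\varepsilon:\Gamma(Z,\omega)\to\cc$ be the counit. For every $F$ on $S\times Z$, we have Grothendieck duality:
\begin{equation}\label{duality}
\Hom_{S\times Z}(F,\omega)\xrightarrow{\ \sim\ }\Hom_S(\pi_*F,\OO_S)\,,\qquad\phi\mapsto\varepsilon\circ\pi_*\phi\,.
\end{equation}
Indeed, it suffices to consider external products of perfect complexes, for which \eqref{duality} follows from the K\"unneth formula and the definition of $\omega$. In particular, $\pi_*(N^\vee\otimes\omega)$ is dual to $\pi_*N$ for perfect $N$.

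Taking $S=Z$ and $F=\OO_\Delta$ in \eqref{duality}, we find a unique morphism
\begin{equation}\label{u}
u:\OO_\Delta\to\pr_2^*\,\omega\qquad\text{with}\qquad\varepsilon\circ\pr_{1*}u=\id_{\OO_Z}\,.
\end{equation}
Its pullback is a morphism $\Delta^*u:\OO_{LZ}\to\omega$ on $Z$. Define
\[\oint=\varepsilon\circ\Delta^*u\,:\ H^0(LZ,\OO)\to\cc\,.\]
With parameters, the same formula defines $\oint:H^0(S\times LZ,\OO)\to H^0(S,\OO)$.

\subsection{The Stokes formula}
Let $\frg=T_Z[-1]$, the shifted tangent complex. Since $\pr_1\circ\Delta=\id$, the cotangent complex of $\Delta$ is $\frg^\vee$. The universal derivation of the $\OO_{Z\times Z}$-algebra $\OO_\Delta$ is therefore a morphism
\[\dd:\OO_\Delta\to\Delta_*\frg^\vee=\pr_1^*\frg^\vee\otimes\OO_\Delta\,.\]
It is $\OO_{Z\times Z}$-linear, satisfies the Leibniz rule, and annihilates 1. Let
\[\partial=\Delta^*\dd:\OO_{LZ}\to\frg^\vee\otimes\OO_{LZ}\,,\]
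the differential along the fibers of $LZ\to Z$.

Let $W$ be a complex on $Z$ and $s$ a section of $W$ over $LZ$. Applying $\id_W\otimes\partial$, we obtain a section of $W\otimes\frg^\vee$ over $LZ$, which we view as a morphism
\[\partial s:\frg\to W\quad\text{on }LZ\,.\]
The operation $s\mapsto\partial s$ commutes with morphisms $W\to W'$ defined on $Z$, and satisfies the Leibniz rule for tensor products of sections.

A \emph{vector field} is a section $\xi$ of $\frg$ over $LZ$. We write
\[\partial_\xi s=(\partial s)(\xi)\,,\qquad\Div\xi=\tr(\partial\xi:\frg\to\frg)\,.\]
For a function $f\in H^0(LZ,\OO)$, the Leibniz rule gives $\Div(f\xi)=\partial_\xi f+f\Div\xi$.

\begin{proposition}\label{stokes}
For every function $f$ and vector field $\xi$ on $LZ$,
\[\oint\big(\partial_\xi f+f\Div\xi\big)=0\,.\]
\end{proposition}

\begin{proof}
We must show $\oint\circ\Div=0$. By definition, $\Div$ is the map on sections induced by $\Delta^*\delta$, where $\delta$ is the composition
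\[\pr_1^*\frg\otimes\OO_\Delta\xrightarrow{\ \id\otimes\dd\ }\pr_1^*(\frg\otimes\frg^\vee)\otimes\OO_\Delta\xrightarrow{\ \tr\ }\OO_\Delta\,.\]
The morphism $\pr_{1*}\dd:\OO_Z\to\frg^\vee$ is $\OO_Z$-linear and annihilates 1, so it is zero. By the projection formula, $\pr_{1*}\delta=0$. Hence $u\circ\delta$ corresponds to zero under \eqref{duality}, so $u\circ\delta=0$. Now apply $\Delta^*$ and $\varepsilon$.
\end{proof}

\subsection{Integrals of traces}

\begin{proposition}\label{lef}
For an endomorphism $\phi$ of a perfect complex $N$ on $S\times Z$,
\[\oint\tr(\phi\,g_N)=\tr(\pi_*\phi)\ \in H^0(S,\OO)\,.\]
In particular, $\oint\tr(g_W)=\chi(Z,W)$ for every perfect $W$ on $Z$.
\end{proposition}

\begin{proof}
By duality and the K\"unneth formula,
\[\End(\pi_*N)=H^0\big(S,\pi_*N\otimes\pi_*(N^\vee\otimes\omega)\big)=\Hom_{S\times Z\times Z}(\pr_2^*N,\ \pr_1^*N\otimes\pr_2^*\,\omega)\,.\]
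A kernel $\theta$ in the last group acts on $\pi_*N$ by pulling back along $\pr_2$, applying $\theta$, and integrating over the second factor of $Z$ with $\varepsilon$. The trace of this endomorphism is given by the duality pairing, and so equals $\varepsilon(\tr\Delta^*\theta)$.

Let $\theta$ be the composition
\[\pr_2^*N\xrightarrow{\ h_N\ }\pr_1^*N\otimes\OO_\Delta\xrightarrow{\ \pr_1^*\phi\,\otimes\,u\ }\pr_1^*N\otimes\pr_2^*\,\omega\,.\]
The first arrow is restriction to the diagonal. By \eqref{u}, $\theta$ therefore acts as $\pi_*\phi$. On the other hand, $\varepsilon(\tr\Delta^*\theta)=\oint\tr(\phi\,g_N)$ by the definitions of $g_N$ and $\oint$.
\end{proof}

Our first quoted result is due to Markarian \cite[Section 2.2]{Mar}, who writes $\mathrm{Ch}(E)$ for $\tr(g_E)$.
\begin{enumerate}
\item[(A)] \emph{For a nonsingular projective variety $Y$, the Hochschild-Kostant-Rosenberg isomorphism $H^0(LY,\OO)\cong\bigoplus_pH^{p,p}(Y)$ takes $\tr(g_E)$ to $\ch(E)$ for all perfect $E$.}
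\end{enumerate}

\begin{corollary}\label{linear}
Let $Y$ be a nonsingular projective variety, and let $\phi$ be an endomorphism of a perfect complex $N$ on $S\times Y$. For perfect $E$ on $Y$, the trace of $\phi$ on $\pi_*(N\otimes E)$ is a linear function of $\ch(E)\in H^*(Y)$.
\end{corollary}

\begin{proof}
By Proposition \ref{lef} for $Z=Y$, the trace is $\oint\tr(\phi\,g_N)\tr(g_E)$. Apply (A).
\end{proof}

\subsection{Leading terms}
The tangent complex $T_Z$ determines a virtual class $[Z]^{vir}$ on the truncation of $Z$. Our second quoted result is the virtual Riemann-Roch theorem of \cite{CFK,FG}; for its formulation on derived schemes, see \cite{LS} and \cite[Section 6]{Khan}.
\begin{enumerate}
\item[(B)] \emph{For every perfect $W$ on $Z$, we have $\chi(Z,W)=\int_{[Z]^{vir}}\ch(W)\,\td(T_Z)$.}
\end{enumerate}

\begin{proposition}\label{leading}
Let $W_1,\dots,W_r$ be perfect complexes on $Z$, and let $a_1,\dots,a_r\geq0$ satisfy $\sum a_i\geq d$. Then
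\[\oint\ \prod_{i=1}^r\tr\big((g_{W_i}-1)^{a_i}\big)=\int_{[Z]^{vir}}\prod_{i=1}^ra_i!\,\ch_{a_i}(W_i)\,.\]
In particular, the left side vanishes if $\sum a_i>d$.
\end{proposition}

\begin{proof}
Let $W$ be perfect and $m\geq1$. The cyclic permutation $\sigma$ splits $W^{\otimes m}$ into eigen-summands $W_\zeta$, indexed by the $m$-th roots of unity. We have
\begin{equation}\label{adams}
\sum_\zeta\zeta\,\tr(g_{W_\zeta})=\tr(\sigma\circ g_W^{\otimes m})=\tr(g_W^m)\,,\qquad\sum_\zeta\zeta\,\ch(W_\zeta)=\sum_jm^j\,\ch_j(W)\,.
\end{equation}
The first formula is an identity for traces in tensor categories. The second is Atiyah's description of the Adams operations \cite{At}. To check it, represent $W$ on the projective truncation by a complex of vector bundles. Neither side depends on the differential, so by the splitting principle we may take $W$ to be a sum of shifted line bundles $\ell[e]$. The summands of $W^{\otimes m}$ moved by $\sigma$ contribute zero, and $(\ell[e])^{\otimes m}$ contributes $(-1)^{e(m-1)}(-1)^{em}\ch(\ell^m)=(-1)^e\ch(\ell^m)$, as required.

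By \eqref{adams}, Proposition \ref{lef}, and (B),
\[\oint\ \prod_i\tr(g_{W_i}^{m_i})=\int_{[Z]^{vir}}\td(T_Z)\prod_i\Big(\sum_jm_i^j\,\ch_j(W_i)\Big)\,.\]
We may allow $m_i=0$, in which case the $i$-th factor on each side is the rank. Now expand $(g_{W_i}-1)^{a_i}$ by the binomial theorem. The sum $\sum_m(-1)^{a-m}\binom am m^j$ is $0$ for $j<a$ and $a!$ for $j=a$. So the $i$-th factor on the right becomes $a_i!\,\ch_{a_i}(W_i)$ plus classes of higher degree. Since $\sum a_i\geq d$, neither these higher classes nor the Todd class can contribute.
\end{proof}

\section{Theorem \ref{main}: Virasoro constraints for stable pairs}\label{pairs}

\subsection{Overview}
Fix $n$ and $\beta$. After rewriting the operators, we express their ingredients as traces on a loop space and apply Proposition \ref{stokes}.

The hypothesis on $X$ is used in two ways. First, $H^i(X,\OO_X)=0$ for $i>0$. Second, by the Lefschetz $(1,1)$ and hard Lefschetz theorems, divisors generate the ring $H^*(X)$. Hence $H^*(X)$ is spanned by the classes
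\[\mu(V)=\ch(V)\,\td(X)\]
of perfect complexes $V$ on $X$.

\subsection{The constraints: power sum form}
We rewrite $\calL^\PT_k$ in a form close to that of \cite{BLM}. The classes $\ch_i(\gamma)$ with $\gamma\in H^{2d}(X)$ and $i+d<3$ vanish for degree reasons. The ideal generated by the corresponding symbols is preserved by $\rmR_k$: if $i+d-3<0\leq i+d-3+k$, the coefficient in $\rmR_k(\ch_i(\gamma))$ is zero. We may therefore work in the quotient $\bbD$ of $\bbD^X_\PT$ by this ideal.

The algebra $\bbD$ is free on the symbols
\[\st_a(\gamma)=-a!\,\ch_{a+3-d}(\gamma)\,,\qquad a\geq0\,,\quad\gamma\in H^{2d}(X)\,,\]
extended linearly in $\gamma$. We give $\st_a(\gamma)$ \emph{weight} $a$, its complex degree on $P_n(X,\beta)$. By Grothendieck-Riemann-Roch,
\begin{equation}\label{grr}
\st_a(\mu(V))=a!\,\ch_a(W_V)\ \in H^*(P_n(X,\beta))\,,\qquad W_V=\pi_*(\II\otimes V)\,.
\end{equation}

The derivations become $\rmR_k(\st_a(\gamma))=a\,\st_{a+k}(\gamma)$. Next, define
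\[\rmQ_{a,b}=-\sum(-1)^{d^R}\,\st_a(\gamma^L)\,\st_b(\gamma^R)\,,\qquad\text{where}\quad\Delta_*\td(X)=\sum\gamma^L\otimes\gamma^R\,.\]
We claim $\rmT_k=\sum_{a+b=k}\rmQ_{a,b}$. For the terms coming from $\td_0$ and $\td_2$, the degrees $d^L$ and $d^R$ have opposite parity, so these terms cancel when the two factors are exchanged. For $\td_1=c_1/2$, we have $d^L+d^R=4$ and $(-1)^{d^R}=(-1)^{d^Ld^R}$, which gives the first sum in $\rmT_k$. For $\td_3=c_1c_2/24$, we have $d^L=d^R=3$, which gives the second. Therefore,
\begin{equation}\label{Lk}
\calL^\PT_k(D)=\rmR_k(D)-\st_{k+1}(\pt)\,\rmR_{-1}(D)+\Big(\sum_{a+b=k}\rmQ_{a,b}-(k+1)\,\st_k(\pt)\Big)D\,.
\end{equation}

\subsection{The derived moduli space}
Our last quoted result is the standard description of stable pairs as complexes with trivial determinant.
\begin{enumerate}
\item[(C)] \emph{Perfect complexes on $X$ form a derived stack $\mathrm{Perf}(X)$ which is locally geometric and locally of finite presentation \cite{TV}. It has a determinant morphism to the derived Picard stack, whose derivative is the trace \cite[Section 3]{STV}. The complexes $I=[\OO_X\to F]$ identify $P_n(X,\beta)$ with an open part of the truncation of the fiber over $\OO_X$, and the trace-free groups $\Ext^i(I,I)_0$ vanish for $i\neq1,2$ \cite[Sections 1 and 2]{PT}.}
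\end{enumerate}
Let $\bP$ be the corresponding open part of the derived fiber. It is a quasi-smooth derived scheme with truncation $P_n(X,\beta)$. The complexes $\II$ and $W_V$ extend to $\bP\times X$ and $\bP$. We apply Section \ref{loops} with $Z=\bP$.

Consider the perfect complexes
\[\calA=\pi_*\sHom(\II,\II)\ \text{ on }\bP\,,\qquad\calH=\pi_*\sHom(\pr_2^*\II,\pr_1^*\II)\ \text{ on }\bP\times\bP\,.\]
Composition makes $\calA=\Delta^*\calH$ an associative algebra and $\calH$ a left $\pr_1^*\calA$-module. The algebra $\calA$ acts on every $W_V$. Since $H^{>0}(X,\OO_X)=0$ and $\II$ has rank 1, the trace on $\II$ gives
\[\Tr:\calA\to\pi_*\OO=\OO_\bP\,,\qquad\Tr(1)=1\,.\]
Hence $\calA=\calA_0\oplus\OO_\bP\cdot1$, where $\calA_0$ is the trace-free part. The identification $\pi_*\OO=\OO_\bP$ is restriction to any point $x\in X$. So $\Tr$ is the trace of the action of $\calA$ on $W_{\OO_x}=\II|_{\bP\times x}$.

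Let $h$ be the section of $\calH\otimes\OO_\Delta$ which corresponds under \eqref{restr} to the unit of $\calA$, and let
\[g=\Delta^*h\ \in\ H^0(L\bP,\calA)=\End_{L\bP\times X}(\II)\,.\]
The natural morphism $\calH\to\sHom(\pr_2^*W_V,\pr_1^*W_V)$ takes $h$ to $h_{W_V}$. Hence $g$ acts on $W_V$ as the monodromy $g_{W_V}$.

If $\alpha$ and $\alpha'$ are sections of $\calA$ over $L\bP$, we write $v\mapsto\alpha\,v\,\alpha'$ for the endomorphism of $\calA$ over $L\bP$ given by left and right multiplication.

\begin{proposition}\label{mc}
There is an isomorphism $\frg\cong\calA_0$ on $\bP$ under which $\partial g:\frg\to\calA$ is $v\mapsto vg$.
\end{proposition}

\begin{proof}
Under \eqref{restr}, the section $\dd h$ of $\calH\otimes\pr_1^*\frg^\vee\otimes\OO_\Delta$ corresponds to a morphism $\kappa:\frg\to\calA$ on $\bP$, the Atiyah class of $\II$ along $\bP$. The section $(\pr_1^*\kappa)\cdot h$ corresponds to $\kappa\cdot1=\kappa$ as well. Therefore $\dd h=(\pr_1^*\kappa)\cdot h$. Applying $\Delta^*$, we find $\partial g=\kappa\cdot g$.

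That $\kappa$ identifies $\frg$ with $\calA_0$ is the usual computation of $T_\bP$, which we recall. The diagonal of $\mathrm{Perf}(X)$ pulls back to the stack over $\bP\times\bP$ of isomorphisms $\pr_2^*\II\to\pr_1^*\II$. This stack is open in the linear stack of sections of $\calH$, so its relative tangent complex is $\calH$. The diagonal copy of $\bP$ maps to it by $h$, with derivative $\kappa$. Thus $\kappa[1]$ is the derivative of $\bP\to\mathrm{Perf}(X)$. As $\bP$ is open in a fiber of the determinant, $\kappa$ identifies $\frg$ with the fiber $\calA_0$ of $\Tr$.\footnote{In \cite{STV}, the derivative of the determinant is computed at closed points. That suffices here. An isomorphism of perfect complexes can be tested at closed points, so we need only add that $\Tr\circ\,\kappa=0$. Now $\Tr\circ\,\kappa$ is the trace of the Atiyah class of $\II|_{\bP\times x}$, a complex with trivial determinant. For a vector bundle, the trace of the Atiyah class is the Atiyah class of the determinant, by Jacobi's formula. Both sides are additive in exact triangles. Finally, every perfect complex on $\bP$ is an iterated extension of shifted vector bundles, since $\bP$ has an ample line bundle: the polarization of $P_n(X,\beta)$ in \cite{LP} is built from determinants of complexes $W_V$.}
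\end{proof}

We identify $\frg$ with $\calA_0$ from now on. The restriction of $T_\bP=\calA_0[1]$ to $P_n(X,\beta)$ is the virtual tangent complex of \cite{PT}. On a projective scheme, the virtual class depends only on the $K$-theory class of that complex \cite{Sie}, so $[\bP]^{vir}=[P_n(X,\beta)]^{vir}$.

\subsection{Descendents as traces}
Let $y=g-1$. By Corollary \ref{linear} with $S=L\bP$, $Y=X$, $N=\II$, and $\phi=y^a$, there are unique functions $\wt_a(\gamma)$ on $L\bP$, linear in $\gamma\in H^*(X)$, with
\[\wt_a(\mu(V))=\tr(y^a\,|\,W_V)\,.\]
Since $\mu(\OO_x)=\pt$, we have $\wt_a(\pt)=\Tr(y^a)$. Let
\[\bbD\to H^0(L\bP,\OO)\,,\qquad D\mapsto\widehat D\]
be the algebra homomorphism sending $\st_a(\gamma)$ to $\wt_a(\gamma)$. By \eqref{grr} and Proposition \ref{leading},
\begin{equation}\label{compare}
\oint\widehat D=\int_{[P_n(X,\beta)]^{vir}}D\qquad\text{for $D$ homogeneous of weight at least $d_\beta$}\,.
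\end{equation}
The quadratic terms of the Virasoro operators are also traces.

\begin{proposition}\label{cardy}
For all $a,b\geq0$, the trace of $v\mapsto y^av\,y^b$ on $\calA$ is $\widehat\rmQ_{a,b}$.
\end{proposition}

\begin{proof}
Apply Corollary \ref{linear} with $S=L\bP$, $Y=X\times X$, and the endomorphism $\phi=y^a\boxtimes(y^b)^\vee$ of $N=\II\boxtimes\II^\vee$, where the external products are taken over $S$. We obtain a linear map $\lambda$ on $H^*(X)\otimes H^*(X)$ satisfying
\[\tr\big(\phi\,|\,\pi_*(N\otimes E)\big)=\lambda\big(\ch(E)\,\td(X\times X)\big)\]
for all perfect $E$ on $X\times X$.

First let $E=U\boxtimes(V^\vee\otimes K_X[3])$. By Serre duality, $\pi_*(N\otimes E)=W_U\otimes W_V^\vee$, and the trace is $\wt_a(\mu(U))\,\wt_b(\mu(V))$. Let $\gamma\mapsto\gamma^\vee$ act on $H^{2d}(X)$ by $(-1)^d$. Since $\td(X)^\vee=e^{-c_1}\td(X)$, we have $\mu(V^\vee\otimes K_X[3])=-\mu(V)^\vee$. By linearity,
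\[\lambda(\gamma\otimes\gamma')=-\,\wt_a(\gamma)\,\wt_b(\gamma'^{\,\vee})\qquad\text{for all }\gamma,\gamma'\in H^*(X)\,.\]

Now let $E$ be the structure sheaf of the diagonal of $X$. Then $\pi_*(N\otimes E)=\calA$, and $\phi$ acts by $v\mapsto y^av\,y^b$. By Grothendieck-Riemann-Roch, the trace is $\lambda(\Delta_*\td(X))=\widehat\rmQ_{a,b}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}
For $k=-1$, formula \eqref{Lk} reads
\[\calL^\PT_{-1}(D)=(1-\st_0(\pt))\,\rmR_{-1}(D)\,.\]
This class vanishes because $\st_0(\pt)=1$ on $P_n(X,\beta)$.

Let $k\geq0$. Since $\calL^\PT_k$ raises weights by $k$, we may assume $D\in\bbD$ is homogeneous of weight $d_\beta-k$. Let $\Pi=\id-1\cdot\Tr$ be the projection of $\calA$ onto $\calA_0=\frg$, and consider the vector field
\[\xi=\Pi(y^{k+1})=y^{k+1}-\wt_{k+1}(\pt)\cdot1\,.\]
By Proposition \ref{mc} and the Leibniz rule, $\partial(y^m)$ is the restriction to $\calA_0$ of the endomorphism
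\[\Psi_m:\calA\to\calA\,,\qquad v\mapsto\sum_{a+b=m-1}y^a\,v\,(y^b+y^{b+1})\,.\]

\vspace{6pt}
\noindent{\bf Step 1.} We compute $\partial_\xi\widehat D$.
\vspace{6pt}

Since $\xi$ commutes with $y$, we have $\partial_\xi(y^a)=a\,\xi\,(y^{a-1}+y^a)$. The trace of the action on $W_V$ is a morphism $\calA\to\OO$ defined on $\bP$, so it commutes with $\partial$. Hence
\[\partial_\xi\,\wt_a(\gamma)=a\,\big(\wt_{a+k}(\gamma)+\wt_{a+k+1}(\gamma)\big)-a\,\wt_{k+1}(\pt)\,\big(\wt_{a-1}(\gamma)+\wt_a(\gamma)\big)\,.\]
As $\partial_\xi$ is a derivation, $\partial_\xi\widehat D=\widehat{D_1}$ for
\[D_1=\Big[\rmR_k(D)-\st_{k+1}(\pt)\,\rmR_{-1}(D)\Big]+\Big[\rmR_{k+1}(D)-\st_{k+1}(\pt)\,\rmR_0(D)\Big]\,.\]

\vspace{6pt}
\noindent{\bf Step 2.} We compute $\Div\xi$.
\vspace{6pt}

Since $\Pi$ is defined on $\bP$, the endomorphism $\partial\xi$ of $\calA_0$ is the restriction of $\Pi\circ\Psi_{k+1}$. By cyclicity of the trace,
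\[\Div\xi=\tr(\Psi_{k+1}\circ\Pi\,|\,\calA)=\tr(\Psi_{k+1}\,|\,\calA)-\Tr\big(\Psi_{k+1}(1)\big)\,.\]
The first term is given by Proposition \ref{cardy}, and $\Psi_{k+1}(1)=(k+1)(y^k+y^{k+1})$. So $\Div\xi=\widehat{D_2}$ for
\[D_2=\Big[\sum_{a+b=k}\rmQ_{a,b}-(k+1)\,\st_k(\pt)\Big]+\Big[\sum_{a+b=k}\rmQ_{a,b+1}-(k+1)\,\st_{k+1}(\pt)\Big]\,.\]

\vspace{6pt}
\noindent{\bf Step 3.} We integrate.
\vspace{6pt}

In $D_1+D_2D$, the first brackets add up to $\calL^\PT_k(D)$ by \eqref{Lk}, which has weight $d_\beta$. The second brackets contribute terms of weight $d_\beta+1$. By Proposition \ref{stokes} and \eqref{compare},
\[0=\oint\big(\partial_\xi\widehat D+\widehat D\,\Div\xi\big)=\int_{[P_n(X,\beta)]^{vir}}(D_1+D_2D)=\int_{[P_n(X,\beta)]^{vir}}\calL^\PT_k(D)\,.\]
This holds for every $n$, which proves Theorem \ref{main} and with it Theorem \ref{toric}. \qed

\subsection{An example}
Before leading terms are taken, Proposition \ref{stokes} gives exact relations among Euler characteristics. We test one of them. The example is not needed for the proof.

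Let $\Sigma$ be a nonsingular projective toric surface with canonical bundle $K$, and take $X=\Sigma\times\mathbb{P}^1$, $\beta=[\mathbb{P}^1]$, and $n=1$. Then $\bP=\Sigma$, and $\II$ is pulled back from the ideal of the diagonal of $\Sigma$. For a line bundle $M$ on $\Sigma$, we have $W_M=\chi(M)-M$ in $K$-theory. The restriction of $\II$ to a point of $X$ has class $J=1-\OO_s$, where $s$ is a point of $\Sigma$.

Take $k=0$ and $f=\tr(g\,|\,W_M)$, so that $\xi=g-\Tr(g)\cdot 1$. Under the integral, $\partial_\xi f$ corresponds to the class $\chi(M)-M^2-J\,W_M$. By Proposition \ref{cardy}, the trace of $v\mapsto vg$ corresponds to $W_K-J$, so $\Div\xi$ corresponds to $1-K-2J$. Proposition \ref{stokes} therefore asserts
\[0=\chi\Big(\chi(M)-M^2+(1-K-3J)\,W_M\Big)=\chi(K\otimes M)+3\chi(M)-\chi(M^2)-3\,.\]
The right side does vanish, by Riemann-Roch on $\Sigma$.

\end{document}
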